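\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[colorlinks=true]{hyperref}

\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\gm{\mathbb{G}_m}
\def\OO{\mathcal{O}}
\def\Spec{\mathrm{Spec}}
\def\CH{\mathrm{CH}}
\def\SH{\mathbf{SH}}
\def\W{\mathbf{W}}
\def\cP{\mathcal{P}}
\def\cG{\mathcal{G}}
\def\tr{\mathrm{tr}}
\def\ini{\mathrm{in}}
\def\lt{\mathrm{lt}}
\def\cl{\mathrm{cl}}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

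\title{{\bf A localization theorem for higher Chow groups\\ of noetherian schemes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Bloch's higher Chow groups satisfy localization on every noetherian, universally catenary scheme with a dimension function.
It follows that the cycle complex of an arithmetic scheme satisfies Zariski and Nisnevich descent,
and that every regular noetherian scheme of finite dimension has a spectral sequence from its higher Chow groups to its $K$-theory.
\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{1}
\tableofcontents
\end{footnotesize}

\section{Introduction}

The higher Chow groups $\CH_r(X,n)$ were defined in \cite{Bloch86} as the homology of a complex $z_r(X,\bullet)$ of cycles on $X\times\Delta^n$ that meet all faces properly.
Localization is a delicate property of these groups, because the closure of such a cycle over an open subscheme can meet the faces badly.
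It was proved by Bloch for quasi-projective schemes over a field \cite{Bloch94},
and by Levine for schemes of finite type over a field or a semilocal Dedekind ring \cite[Theorem 1.7]{Levine01};
see \cite{Park21} for a cubical account over fields.
Over other Dedekind rings, $\Z$ included, it has been available only after Zariski sheafification on the base.
Accordingly, the motivic cohomology of an arithmetic scheme is defined as a hypercohomology group, see \cite{Geisser04} and \cite[\S4]{Hoyois21}.
We know of no earlier result for general bases of higher dimension.
Our main result, Theorem \ref{thm:main} below, removes the restriction on the base.

\begin{thm*}
Let $X$ be a noetherian, universally catenary scheme with a dimension function,
and let $Z\subset X$ be a closed subscheme with complement $U$.
Then for every $r\in\Z$ the restriction map
\[
z_r(X,\bullet)/z_r(Z,\bullet)\to z_r(U,\bullet)
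\]
is a quasi-isomorphism. In particular, there is a long exact sequence
\[
\cdots\to \CH_r(Z,n)\to \CH_r(X,n)\to \CH_r(U,n)\to \CH_r(Z,n-1)\to\cdots.
\]
\end{thm*}

These are the hypotheses under which ordinary Chow groups are developed in \cite{Stacks}.
They hold for every scheme of finite type over a regular noetherian scheme.
The same proof gives localization for the homotopy coniveau towers of $G$-theory and of any motivic spectrum over $X$.
For motivic spectra this was known over a semilocal base of dimension at most one with infinite residue fields,
by \cite[Theorem 3.2.1]{Levine08}, which also covers $S^1$-spectra.
We deduce the following result, see Theorem \ref{thm:ss} and Corollary \ref{cor:rational}.

\begin{thm*}
For every regular noetherian scheme $X$ of finite dimension there is a strongly convergent spectral sequence
\[
E_2^{p,q}=\CH^{-q}(X,-p-q)\Longrightarrow K_{-p-q}(X).
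\]
It degenerates rationally and yields isomorphisms $\CH^q(X,n)_\Q\cong K_n(X)^{(q)}_\Q$.
\end{thm*}

Over fields this spectral sequence is due to Bloch--Lichtenbaum, Friedlander--Suslin \cite{FS02} and Levine \cite{Levine08},
and we use their result for the spectrum of a field.
Levine constructed it for schemes of finite type over a Dedekind ring, with hypercohomology groups as input \cite{Levine01}.

Bloch and Levine improve the position of a cycle by subdividing the simplex at a general point of a torus.
Over $\Z$ there is no such point, since $\gm(\Z)=\{\pm1\}$.
We subdivide at the universal point instead, which replaces $X$ by $X\times\gm^{N+1}$, and then cancel the factors $\gm$.
The device for this comes from the cancellation theorems of Voevodsky \cite[\S4]{Voevodsky10} and Fasel--{\O}stv{\ae}r \cite[\S\S2--3]{FO17}.
There one intersects a correspondence with the divisor of a quotient of two monic polynomials, chosen relative to its support, and pushes forward.
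Such a divisor is finite over the base and can serve as a general point of $\gm$ over any ring.
For motivic spectra its degree is a quadratic invariant, as in \cite{FO17}.
Monic polynomials were used in a related way to handle finite fields in \cite[Appendix B]{EHKSY21} and \cite{DK18}.

\subsection*{Notation}
We fix a noetherian, universally catenary scheme $X$ with a dimension function $\delta$,
a closed subscheme $Z$ with complement $U$, and an integer $r$.
If $Y$ is of finite type over $X$ and $y\in Y$ lies over $x$,
then $\delta(y):=\delta(x)+\mathrm{trdeg}(k(y)/k(x))$ defines a dimension function on $Y$.
For a locally closed subset $W\subset Y$ we let $\delta(W)$ be the supremum of $\delta$ on $W$, so that
\begin{equation}\label{eq:delta}
\delta(\overline W)=\delta(W)=\sup_{x\in X}\,\bigl(\delta(x)+\dim W_x\bigr).
\end{equation}
Finite morphisms preserve $\delta$.
A closed subset of $W$ containing no generic point of $W$ has $\delta\leq\delta(W)-1$.

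The letter $P$ denotes a smooth affine $\Z$-scheme of constant relative dimension $d_P$.
Products over $\Z$ are written by juxtaposition, as in $YP$.
For a locally closed subset $\Gamma\subset YP$ we set
\[
\delta(\Gamma/P):=\sup\,\bigl(\delta(x)+\dim\Gamma_s\bigr).
\]
Here $x$ runs over $X$, $s$ runs over the points of $P$ with values in field extensions $\kappa$ of $k(x)$,
and $\Gamma_s\subset Y_x\otimes\kappa$ is the fiber.
This number does not increase under base change in $P$, and (\ref{eq:delta}) gives
\begin{equation}\label{eq:fiber}
\delta(\Gamma)\leq\delta(\Gamma/P)+d_P.
\end{equation}

Let $\Delta^n=\Spec(\Z[t_0,\dots,t_n]/(\sum t_j-1))$.
For $\emptyset\neq J\subset[n]=\{0,\dots,n\}$, the face $\Delta^J$ is defined by $t_j=0$ for $j\notin J$.
Let $C$ be a split torus over $\Z$, possibly trivial.
A closed subset $W\subset YC\Delta^n$ is \emph{good} if
\[
\delta(W\cap YCF)\leq r+d_C+d_F
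\]
for every face $F$, including $\Delta^n$ itself.
A closed subset of $UC\Delta^n$ is \emph{extendable} if its closure in $XC\Delta^n$ is good.
Both properties are stable under passing to closed subsets, under finite unions,
and under inverse image along simplicial operators and along the projection $\gm C\to C$.

The group $z_r(Y,n)$ is free on the irreducible good subsets $W\subset Y\Delta^n$ with $\delta(W)=r+n$.
Face maps are intersections with Cartier divisors, and degeneracies are flat pull-backs.
The $n$th homology group of $z_r(Y,\bullet)$ is $\CH_r(Y,n)$.
If $X$ is regular we take $\delta(x)=-\dim\OO_{X,x}$ and write $\CH^q(X,n):=\CH_{-q}(X,n)$.

\subsection*{Outline of the paper}
In \S\ref{sec:divisors} we attach to a theory with supports a complex $Q$ which measures the failure of localization,
and we show that its homology injects when a factor $\gm$ is added.
In \S\ref{sec:initial} we bound the dimensions of toric degenerations of a closed subset of a torus over a noetherian base.
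This bound is used in \S\ref{sec:subdivision} to show that every homology class of $Q$ dies after adding finitely many factors $\gm$.
The localization theorems follow in \S\ref{sec:localization}, and the spectral sequence in \S\ref{sec:ss}.
The proof of localization is self-contained and does not use the moving lemmas of \cite{Bloch94} or \cite{Levine01}.

\section{Cartier divisors and cancellation of parameters}
\label{sec:divisors}

\subsection{Divisors of degree one}
In this section $h\in\Z[t]$ always denotes a monic polynomial of even degree with $h(0)=0$.
We consider the rational function
\[
g_h:=(1+th)/(1+h),
\]
and let $D_h\subset\A^1_\Z$ be the union of the zero loci of its numerator and denominator.
These two polynomials are monic with constant term $1$.
Hence $D_h$ is contained in $\gm$, and it is finite and surjective over $\Spec(\Z)$.

\begin{lem}\label{lem:avoid}
Every finite set of points of $\gm$ is disjoint from $D_h$ for some $h$.
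\end{lem}
\begin{proof}
Specialize each of the points to a closed point of $\A^1_\Z$,
and choose monic polynomials $h_i\in\Z[t]$ vanishing at these closed points.
For $h=(t\prod h_i)^2$ the closed set $D_h$ misses the zero locus of $h$.
It therefore misses the closed points and all their generizations.
\end{proof}

\subsection{Theories with supports}
A \emph{pair on $P$} is a pair $\W=(W,W')$ of closed subsets $W'\subset W\subset UP$.
A morphism $\phi\colon(P_1,\W_1)\to(P,\W)$ is a morphism $\phi\colon P_1\to P$ such that $\phi^{-1}(W)\subset W_1$ and $\phi^{-1}(W')\subset W_1'$.
Let $p\colon\gm P\to P$ be the projection.
For a pair $\W$ on $\gm P$ we define a pair $\W^h$ on $P$ by
\[
W^h:=p(W\cap UD_hP),\qquad W'^h:=p(W'\cap UD_hP).
\]
This operation commutes with inverse images in $P$, and $(p^{-1}\W)^h=\W$ for every pair $\W$ on $P$.

\begin{defn}\label{def:theory}
A \emph{theory with supports} is a contravariant functor $(P,\W)\mapsto A(P,\W)$ to abelian groups with the following properties.
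\begin{itemize}
\item[(1)] $A(P,\W)=0$ if $W'=W$.
\item[(2)] For every $h$ there are homomorphisms $\rho_h\colon A(\gm P,\W)\to A(P,\W^h)$,
natural for morphisms of the form $1\times\phi$, such that $\rho_h\circ p^*$ is the identity.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:examples}
The following are theories with supports:
\begin{itemize}
\item[(a)] the Chow groups $\CH_{r+d_P}(W\setminus W')$;
\item[(b)] the $G$-groups $G_q(W\setminus W')$, for fixed $q\in\Z$;
\item[(c)] the groups $[\Sigma^q\Sigma^\infty M(P,\W),E]$, for fixed $q\in\Z$ and $E\in\SH(X)$,
where $M(P,\W):=(UP\setminus W')/(UP\setminus W)$.
\end{itemize}
\end{lem}
\begin{proof}
Property (1) is clear in each case.
For (2) we construct natural maps $\tr_f$ for $f\in\{1+th,\,1+h\}$ and set $\rho_h:=\tr_{1+th}-\tr_{1+h}$.
Given a pair $\W$ on $\gm P$, write
\[
Y:=UP\setminus W'^h,\qquad \Omega:=U\gm P\setminus W',\qquad V:=\Spec(\Z[t]/(f))\times Y.
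\]
Then $V$ is contained in $\Omega$, and $V\to Y$ is finite free of degree $\deg f$ and maps $W\cap V$ into $W^h$.

(a) A morphism $UP_1\to UP$ induced by $\phi$ is the composite of its graph, which is a regular immersion, and a smooth projection.
It therefore has a refined Gysin map.
These maps are compatible with composition and commute with proper push-forward, flat pull-back and intersection with Cartier divisors
\cite[Chow Homology, Gysin maps for local complete intersection morphisms]{Stacks}.
We define $\phi^*$ as the Gysin map, followed by restriction to the complement of $W_1'$ and push-forward to $W_1\setminus W_1'$.
To define $\tr_f$, restrict to the part over $Y$, intersect with the divisor $V$, and push forward.
Then $\tr_f\circ p^*$ is multiplication by $\deg f$, and (2) follows.

(b) By d\'evissage, $G_q(W\setminus W')$ is the $q$th $K$-group of bounded coherent complexes on $UP\setminus W'$ supported on $W\setminus W'$.
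The morphisms just considered have finite Tor-dimension, and we let $\phi^*$ be the derived pull-back.
We let $\tr_f$ be derived restriction to $V$ followed by push-forward to $Y$.
It is natural by base change for the finite flat map $V\to Y$,
and $\tr_f\circ p^*=\deg f$ by the projection formula.

(c) The pointed sheaf $M(P,\W)$ is covariant in $(P,\W)$.
The set $K:=W\cap V$ is closed in $\PP^1Y$, misses $\infty\times Y$, and lies over $W^h$.
The scheme $\Omega_Y:=\Omega\cap\gm Y$ is an open neighborhood of $K$ in $\PP^1Y$.
We obtain natural maps of pointed Nisnevich sheaves
\[
(\PP^1,\infty)\wedge M(P,\W^h)\to\frac{\PP^1Y}{\PP^1Y\setminus K}\cong\frac{\Omega_Y}{\Omega_Y\setminus K}
\xrightarrow{(f,\,\mathrm{incl})}(\A^1/\gm)\wedge M(\gm P,\W).
\]
Since both spheres are invertible in $\SH(X)$, their composite defines $\tr_f$.

For any monic polynomial $f$, let $\theta_f\colon(\PP^1,\infty)\to\A^1/\gm$ be the collapse onto the zero locus of $f$ followed by $f$.
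We identify the two spheres by the equivalence $\theta_t$.
Then $\tr_f\circ p^*$ is multiplication by the stable class of $\theta_f$.
Linear interpolation between monic polynomials shows that this class depends only on $d=\deg f$; call it $\theta(d)$.
The zero locus of $t^d(1+t)$ is the disjoint union of the loci $t=0$ and $t=-1$, so $\theta(d+1)$ is a sum of two local terms.
At $t=0$ the homotopy $t^d(1+st)$ identifies the term with $\theta(d)$.
At $t=-1$ put $v=1+t$. The homotopy $v(sv-1)^d$ identifies the term with that of $(-1)^dv$.
For even $d$ we get $\theta(d+1)=\theta(d)+1$, which proves (2).
\end{proof}

\subsection{Cancellation}
We fix a theory with supports $A$.
A pair $\W$ on $C\Delta^n$ is \emph{admissible} if $W$ is good and $W'$ is extendable.
The admissible pairs form a directed set under inclusion.

\begin{defn}
We let $Q(C,\bullet)$ be the simplicial abelian group with
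\[
Q(C,n):=\colim_{\W\ \mathrm{admissible}}A(C\Delta^n,\W).
\]
When $C$ is trivial we write $Q(\bullet)$.
\end{defn}

\begin{lem}\label{lem:adapted}
Given finitely many admissible pairs $\W$ on schemes of the form $\gm C\Delta^n$,
there exists $h$ such that all the pairs $\W^h$ are admissible.
\end{lem}
\begin{proof}
Consider the generic points of the sets $W\cap U\gm CF$ and $\overline{W'}\cap X\gm CF$, for all given pairs and all faces $F$.
By Lemma \ref{lem:avoid} we can choose $D_h$ disjoint from their images in $\gm$.
Intersecting any of these sets with the inverse image of $D_h$ lowers $\delta$ by at least one, and $p$ is finite on the intersection.
Hence $W^h$ is good.
So is the closed set $p(\overline{W'}\cap XD_hC\Delta^n)$, and it contains $W'^h$.
\end{proof}

\begin{prop}\label{prop:cancel}
For every split torus $C$, the pull-back $Q(\bullet)\to Q(C,\bullet)$ is injective on homology.
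\end{prop}
\begin{proof}
By induction on $d_C$ it suffices to treat $p^*\colon Q(C,\bullet)\to Q(\gm C,\bullet)$.
Let $\alpha\in Q(C,n)$ and suppose that
\[
p^*\alpha=\textstyle\sum_i(-1)^i\partial_i\beta,\qquad \beta\in Q(\gm C,n+1).
\]
Represent $\beta$ on an admissible pair $\W_2$.
After choosing a representative of $\alpha$, the equation holds in $A(\gm C\Delta^n,\W_1)$ for a large enough admissible pair $\W_1$.
Choose $h$ such that $\W_1^h$ and $\W_2^h$ are admissible, and apply $\rho_h$.
By Definition \ref{def:theory}(2) we obtain $\alpha=\sum_i(-1)^i\partial_i\rho_h(\beta)$ in $Q(C,n)$.
\end{proof}

\section{Initial forms and toric degenerations}
\label{sec:initial}

The result of this section takes the place of the blow-ups of faces in \cite{Bloch94} and \cite{Levine01}.
Over a field it is a form of the existence of tropical compactifications \cite{Tevelev07}.
We derive it from universal Gr\"obner bases \cite[Chapter 1]{Sturmfels96},
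using the compactness argument of \cite{Sikora04}, and we give the details because our coefficient ring is not a field.

Let $B$ be a scheme of finite type over $X$, let $T=\gm^e$, and let $V\subset BT$ be closed.
For $w\in\Z^e$ we write $u\mapsto u^w$ for the corresponding cocharacter of $T$.
In the next two lemmas $B=\Spec(R)$ is affine and $I\subset R[t_1^{\pm1},\dots,t_e^{\pm1}]$ is the ideal of $V$.
For a nonzero Laurent polynomial $f=\sum b_\nu t^\nu$, let $\ini_w(f)$ be the sum of the nonzero terms for which $\langle w,\nu\rangle$ is minimal.
Let $V_w\subset BT$ be the common zero locus of the $\ini_w(f)$ for $0\neq f\in I$.

\begin{lem}\label{lem:dimension}
We have $\delta(V_w)\leq\delta(V)$.
\end{lem}
\begin{proof}
Let $\Gamma_w\subset BT\A^1$ be the closure of the set of $(b,c,u)$ with $u\neq0$ and $(b,cu^w)\in V$.
This set is isomorphic to $V\gm$, and no generic point of $\Gamma_w$ lies in $u=0$.
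Hence the part of $\Gamma_w$ over $u=0$ has $\delta\leq\delta(V)$, and it suffices to show that it contains $V_w$.

Let $\tilde I$ be the intersection of $R[c^{\pm1},u]$ with the ideal of $R[c^{\pm1},u^{\pm1}]$ generated by the $f(cu^w)$, $f\in I$.
It cuts out $\Gamma_w$, and it is homogeneous for the grading $\deg c^\nu=\langle w,\nu\rangle$, $\deg u=-1$.
If $\tilde f\in\tilde I$ is homogeneous, then $f:=\tilde f(c,1)$ lies in $I$, and $\tilde f(c,0)$ is either $\ini_w(f)$ or zero.
So $\tilde f(c,0)$ vanishes on $V_w$.
\end{proof}

\begin{lem}\label{lem:basis}
There is a finite set $\cG\subset I\setminus\{0\}$ such that, for every $w\in\Z^e$,
the set $V_w$ is the common zero locus of the $\ini_w(g)$ with $g\in\cG$.
\end{lem}
\begin{proof}
Let $\hat I$ be the set of homogeneous polynomials $f\in R[t_0,\dots,t_e]$ with $f(1,t_1,\dots,t_e)\in I$.
Up to a monomial factor, every element of $I$ arises in this way.
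The total group orders $\prec$ on $\Z^{e+1}$ form a closed subset of $\{\pm\}^{\Z^{e+1}\setminus0}$, hence a compact space.
Let $\lt_\prec(f)$ be the nonzero term of $f$ with the least exponent,
and let $J_\prec$ be the ideal generated by the $\lt_\prec(f)$ for $0\neq f\in\hat I$.
Since $R$ is noetherian, $J_\prec$ is generated by the least terms of a finite set $\cG_\prec\subset\hat I$.

Suppose that the order $\prec'$ selects the same least terms of the elements of $\cG_\prec$; this is an open condition on $\prec'$.
Then $J_\prec\subset J_{\prec'}$, and we claim that equality holds.
Otherwise there is $f\in\hat I$ with $\lt_{\prec'}(f)\notin J_\prec$.
A term $bt^\nu$ of $f$ lying in $J_\prec$ can be removed by subtracting term multiples of elements of $\cG_\prec$,
in such a way that only terms with exponents $\succ'\nu$ are otherwise affected.
Do this for the finitely many exponents of the given degree, in increasing order for $\prec'$.
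The term $\lt_{\prec'}(f)$ survives, so we obtain a nonzero element of $\hat I$ none of whose nonzero terms lies in $J_\prec$.
This contradicts the definition of $J_\prec$.

By compactness there is a finite set $\hat\cG\subset\hat I$ whose least terms generate $J_\prec$ for every order $\prec$.
Given $w$, give $t_0$ weight zero and choose an order $\prec$ which first compares $w$-weights.
Removing least terms repeatedly, we write any nonzero $f\in\hat I$ as a sum of elements $bt^\nu g$ with $g\in\hat\cG$,
where the exponent of $t^\nu\lt_\prec(g)$ is $\succeq$ that of $\lt_\prec(f)$.
Taking the part of least weight shows that $\ini_w(f)$ lies in the ideal generated by the $\ini_w(g)$.
We obtain $\cG$ by setting $t_0=1$.
\end{proof}

\begin{prop}\label{prop:toric}
For $B$ and $V$ as above there is a finite set $\Lambda$ of linear forms $\Z^e\to\Z$ with the following property.
Let $w(1),\dots,w(m)\in\Z^e$ be vectors on which no form in $\Lambda$ takes both a positive and a negative value.
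Let $\Gamma$ be the closure in $BT\A^m$ of
\[
\bigl\{(b,c,u)\in BT\gm^m \;\big|\; (b,\,c\,u_1^{w(1)}\cdots u_m^{w(m)})\in V\bigr\}.
\]
Then $\delta(\Gamma/\A^m)\leq\delta(V)$.
\end{prop}
\begin{proof}
Using a finite open cover we may assume that $B$ is affine.
Take $\cG$ as in Lemma \ref{lem:basis}.
Let $\Lambda$ consist of the forms $\langle-,\nu-\nu'\rangle$, where $\nu$ and $\nu'$ are exponents of one and the same element of $\cG$.

For $g=\sum b_\nu t^\nu\in\cG$, choose an exponent $\nu_0$ of $g$ of least weight for $\sum_iw(i)$.
For any exponent $\nu$ of $g$, the integers $\langle w(i),\nu-\nu_0\rangle$ have nonnegative sum and do not take both signs.
So they are all nonnegative, and
\[
\tilde g:=\sum_\nu b_\nu c^\nu\prod_iu_i^{\langle w(i),\nu-\nu_0\rangle}
\]
is a regular function on $BT\A^m$. It vanishes on $\Gamma$.

Now let $x\in X$, let $\kappa$ be an extension of $k(x)$, and let $u\in\kappa^m$. Put
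\[
w:=\sum_{u_i=0}w(i),\qquad c_0:=\prod_{u_i\neq0}u_i^{w(i)}\in T(\kappa).
\]
The terms of $\tilde g$ that survive at $u$ are those of least $w$-weight.
Thus $\tilde g(c,u)$ is a unit multiple of $\ini_w(g)(cc_0)$.
It follows that the fiber $\Gamma_u$ is contained in the translate of $(V_w)_x\otimes\kappa$ by $c_0^{-1}$.
By Lemma \ref{lem:dimension} and (\ref{eq:delta}), its dimension is at most $\delta(V)-\delta(x)$.
\end{proof}

\section{Subdivision at the universal point}
\label{sec:subdivision}

We fix $N\geq1$ and put $C:=\gm^{N+1}$, with coordinates $c_0,\dots,c_N$.
Following Bloch and Levine, we subdivide $\Delta^N$ by means of cubes that are parametrized by monomials.
In our version the cubes form a collar around a smaller simplex, and the homotopy to the identity simply shrinks this collar.

Let $\Sigma$ be a triangulation with rational vertices of the real simplex $\{w\in\R_{\geq0}^{N+1}\mid\sum w_j=1\}$.
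We replace each vertex by a positive multiple $w\in\N^{N+1}$.
We regard $\Sigma$ as the poset of its simplices $\tau$, viewed as sets of such vectors, and we include $\tau=\emptyset$.
For $\emptyset\neq J\subset[N]$ put
\[
\Sigma_J:=\{\tau\in\Sigma\mid w_j=0\text{ for all }w\in\tau,\ j\in J\},\qquad\Sigma_J^\circ:=\Sigma_J\setminus\{\emptyset\}.
\]
Let $\Delta[J]$ be the nerve of the ordered set $J$, and write $\Delta[N]$ for the nerve of $[N]$.
Inside $\mathrm{Nerve}(\Sigma)\times\Delta[N]$ we consider the simplicial subsets
\[
\cP:=\bigcup_J\mathrm{Nerve}(\Sigma_J)\times\Delta[J],\qquad
\partial\cP:=\bigcup_J\mathrm{Nerve}(\Sigma_J^\circ)\times\Delta[J].
\]

\begin{lem}\label{lem:ball}
The projection $(\cP,\partial\cP)\to(\Delta[N],\partial\Delta[N])$ induces an isomorphism on relative homology.
\end{lem}
\begin{proof}
Filter $\cP$ by the inverse images of the skeleta of $\Delta[N]$.
The successive quotients are wedges of the pointed simplicial sets $\mathrm{Nerve}(\Sigma_J)_+\wedge(\Delta[J]/\partial\Delta[J])$,
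and likewise for $\partial\cP$ with $\Sigma_J^\circ$ in place of $\Sigma_J$.
The nerve of $\Sigma_J$ is contractible because $\Sigma_J$ has a least element.
The nerve of $\Sigma_J^\circ$ is empty for $J=[N]$.
Otherwise it triangulates a face of the real simplex and is contractible.
Hence $\cP\to\Delta[N]$ and $\partial\cP\to\partial\Delta[N]$ are homology isomorphisms.
\end{proof}

An $m$-simplex $\xi$ of $\cP\times\Delta[1]$ consists of chains
\[
\tau_0\subset\dots\subset\tau_m,\qquad j_0\leq\dots\leq j_m,\qquad\varepsilon_0\leq\dots\leq\varepsilon_m,
\]
with $\varepsilon_i\in\{0,1\}$ and $\tau_m\in\Sigma_J$ for $J:=\{j_0,\dots,j_m\}$.
Let $s_0,\dots,s_m$ be the coordinates on $\Delta^m$. For vertices $w$ of $\Sigma$ and $j\in[N]$ we set
\[
u_w:=\sum_{i\,:\,w\notin\tau_i}s_i,\qquad a_j:=\sum_{i\,:\,j_i=j}s_i,\qquad
\lambda:=\sum_{i\,:\,\varepsilon_i=1}s_i,\qquad\mu_j:=\lambda\prod_wu_w^{w_j}.
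\]
Note that $u_w=1$ for $w\notin\tau_m$. Therefore $\mu_j=\lambda$ for $j\in J$, while $a_j=0$ for $j\notin J$.

\begin{defn}
The morphism $H_\xi\colon C\Delta^m\to\Delta^N$ is given by
\begin{equation}\label{eq:H}
t_j=c_j\mu_j+\Bigl(1-\sum_{l=0}^Nc_l\mu_l\Bigr)a_j,\qquad j\in[N].
\end{equation}
\end{defn}

The functions $u_w$, $a_j$ and $\lambda$ are affine-linear, and their values at the $i$th vertex depend only on $(\tau_i,j_i,\varepsilon_i)$.
Hence $H_{\sigma^*\xi}=H_\xi\circ(1\times\sigma)$ for every simplicial operator $\sigma$.

\begin{lem}\label{lem:homotopy}
Let $\xi$ be an $m$-simplex of $\cP\times\Delta[1]$.
\begin{itemize}
\item[(i)] If $\xi$ lies in $\cP\times\{0\}$, then $H_\xi$ is the projection to $\Delta^m$ followed by the simplicial operator $i\mapsto j_i$.
\item[(ii)] If $\xi$ lies in $\partial\cP\times\Delta[1]$, then $H_\xi$ factors through a proper face of $\Delta^N$.
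\item[(iii)] Inverse image along $H_\xi$ preserves good subsets and extendable subsets.
\end{itemize}
\end{lem}
\begin{proof}
In (i) we have $\lambda=0$, so $t_j=a_j$.
In (ii), choose $w\in\tau_0$ and $j$ with $w_j>0$. Then $u_w=0$ and $j\notin J$, so $t_j=0$.

For (iii) it suffices to treat good subsets $W\subset Y\Delta^N$, where $Y$ is $U$ or $X$.
As the faces of $\xi$ are again simplices of $\cP\times\Delta[1]$, we only need to prove
\[
\delta(H_\xi^{-1}(W))\leq r+N+1+m.
\]
On the locus $\lambda=0$ the map $H_\xi$ agrees with the map in (i), which preserves good subsets. So the bound holds there.

Next let $x\in Y$, and let $s\in\Delta^m(\kappa)$ be a point over an extension of $k(x)$ with $\lambda(s)\neq0$.
The set $L:=\{j\mid\mu_j(s)\neq0\}$ contains $J$.
Formula (\ref{eq:H}) defines an affine-linear map $\A^{N+1}_\kappa\to\Delta^L_\kappa$ in the variables $c$.
It is surjective: a point $t\in\Delta^L$ is the image of any $c$ with $c_j\mu_j=t_j$ for $j\in L$.
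Its fibers thus have dimension $N+2-|L|$.
Since $W$ is good, the fiber of $W\cap Y\Delta^L$ over $x$ has dimension at most $r+|L|-1-\delta(x)$.
So the fiber of $H_\xi^{-1}(W)$ over $s$ has dimension at most $r+N+1-\delta(x)$, and we conclude by (\ref{eq:fiber}).
\end{proof}

\begin{lem}\label{lem:extend}
Let $W\subset U\Delta^N$ be good.
The triangulation $\Sigma$ can be chosen so that $H_\xi^{-1}(W)$ is extendable for every simplex $\xi$ of $\cP\times\{1\}$.
\end{lem}
\begin{proof}
Let $\emptyset\neq J\subset L\subset[N]$, and put
\[
J':=J\setminus\{\min J\},\qquad B:=X\A^{J'},\qquad T:=\gm^{L\setminus J}.
\]
The $t_j$ with $j\in L\setminus\{\min J\}$ are affine coordinates on $\Delta^L$.
They identify $BT$ with an open subscheme of $X\Delta^L$.
Let $V_{J,L}$ be the closure in $BT$ of $W\cap BT$, so that $\delta(V_{J,L})\leq r+|L|-1$.
Proposition \ref{prop:toric} attaches to $V_{J,L}$ a finite set of linear forms on $\Z^{L\setminus J}$, which we regard as forms on $\R^{N+1}$.
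The kernels of all these forms, for all $J\subset L$, cut the real simplex into rational polytopes.
We let $\Sigma$ be the barycentric subdivision of this decomposition.
Then none of the forms takes both signs on a simplex of $\Sigma$.

Now fix $\xi$, put $\tau:=\tau_m$, and let $J=\{j_0,\dots,j_m\}$.
With $\lambda=1$, and with $(u_w)_{w\in\tau}$ and $(a_j)_{j\in J}$ treated as coordinates,
formula (\ref{eq:H}) defines a morphism $H\colon C\A^\tau\Delta^J\to\Delta^N$.
The map $H_\xi$ is the composite of $H$ with the map induced by $(u,a)\colon\Delta^m\to\A^\tau\Delta^J$.
Put $\Theta:=H^{-1}(W)$, and take closures over $X$. We claim that
\begin{equation}\label{eq:claim}
\delta(\overline\Theta/\A^\tau\Delta^J)\leq r+N+1.
\end{equation}
The closure of $H_\xi^{-1}(W)$ lies in the inverse image of $\overline\Theta$.
So (\ref{eq:claim}), together with (\ref{eq:fiber}) for each face of $\Delta^m$, implies the lemma.

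For $\tau'\subset\tau$, let $\Theta_{\tau'}$ be the part of $\Theta$ where $u_w\neq0$ exactly for $w\in\tau'$.
It suffices to prove (\ref{eq:claim}) for the closure of each $\Theta_{\tau'}$.
This closure lies over the coordinate subspace $\A^{\tau'}\subset\A^\tau$.
Put
\[
L:=\{j\mid w_j=0\text{ for all }w\in\tau\setminus\tau'\}\supset J.
\]
Over $\A^{\tau'}$, the components $H_j$ of $H$ satisfy
\[
H_j=0\quad(j\notin L),\qquad H_j=c_j\prod_{w\in\tau'}u_w^{w_j}\quad(j\in L\setminus J).
\]
Let $\Gamma\subset BT\A^{\tau'}$ be the set that Proposition \ref{prop:toric} associates to $V_{J,L}$ and the vectors $(w_j)_{j\in L\setminus J}$, $w\in\tau'$.
Consider the $X$-morphism
\[
\pi\colon XC\A^{\tau'}\Delta^J\to BT\A^{\tau'},\qquad
(c,u,a)\mapsto\bigl((H_j)_{j\in J'},\,(c_j)_{j\in L\setminus J},\,u\bigr).
\]
The formulas for $H_j$ show that $\pi(\Theta_{\tau'})\subset\Gamma$.
Hence the closure of $\Theta_{\tau'}$ lies in $\pi^{-1}(\Gamma)$.

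Fix a point $(u,a)$ with values in an extension $\kappa$ of $k(x)$, where $x\in X$.
As a function of $c$, the first two components of $\pi$ define an affine-linear map $\A^{N+1}_\kappa\to\A^{|L|-1}_\kappa$.
This map is surjective.
Indeed, $\mu_j=1$ for $j\in J$, so whatever the other $c_j$ are, we can choose $c_{\min J}$ with $\sum c_l\mu_l=1$, and then $H_j=c_j$ for $j\in J'$.
By Proposition \ref{prop:toric}, the fiber of $\pi^{-1}(\Gamma)$ over $(u,a)$ therefore has dimension at most
\[
\bigl(r+|L|-1-\delta(x)\bigr)+\bigl(N+2-|L|\bigr)=r+N+1-\delta(x).
\]
This proves (\ref{eq:claim}).
\end{proof}

\begin{ex}
Take $X=\Spec(\Z)$, $U=\Spec(\Z[1/2])$, $r=-2$, and let $W\subset U\Delta^2$ be given by $t_1=2$, $t_2=4$.
It is good, but its closure meets the vertex $t_1=t_2=0$ over the prime $2$.
For $J=\{0\}$ and $\tau=\{(0,1,0),(0,1,2)\}$, the map $H$ is given by $t_1=c_1u_1u_2$ and $t_2=c_2u_2^2$.
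The relation $t_1^2=t_2$ on $W$ gives $c_1^2u_1^2=c_2$ on $\Theta$.
So $u_1$ is a unit on $\overline\Theta$, which therefore misses the vertex $u_1=u_2=0$.
\end{ex}

\begin{thm}\label{thm:acyclic}
For every theory with supports, the complex $Q(\bullet)$ is acyclic.
\end{thm}
\begin{proof}
A good subset of $U\Delta^0$ is extendable by (\ref{eq:delta}), so $Q(0)=0$ by Definition \ref{def:theory}(1).
A homology class of degree $N\geq1$ is represented by an element $\alpha\in Q(N)$ with $\partial_j\alpha=0$ for all $j$.
Suppose $\alpha$ comes from the admissible pair $(W,W')$, and choose $\Sigma$ for $W$ as in Lemma \ref{lem:extend}.
By Lemma \ref{lem:homotopy}(iii), each $H_\xi$ induces a homomorphism $Q(N)\to Q(C,m)$.
We obtain a map of simplicial sets
\[
\Phi\colon\cP\times\Delta[1]\to Q(C,\bullet),\qquad\xi\mapsto H_\xi^*\alpha.
\]

If $\xi$ lies in $\cP\times\{1\}$, then $(H_\xi^{-1}(W),H_\xi^{-1}(W))$ is an admissible pair.
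So $\Phi(\xi)=0$ by Definition \ref{def:theory}(1).

If $\xi$ lies in $\partial\cP\times\Delta[1]$, then $H_\xi$ is the composite of a map $H'\colon C\Delta^m\to\Delta^{N-1}$ and the $j$th coface, for some $j$.
A good or extendable subset of a face is also good or extendable as a subset of $\Delta^N$.
Hence $H'$ preserves admissible pairs, and $\Phi(\xi)=H'^*\partial_j\alpha=0$.

Thus the restriction of $\Phi$ to $\cP\times\{0\}$ induces a homomorphism from $H_N(\cP,\partial\cP)$ to the $N$th homology of $Q(C,\bullet)$,
and by homotopy invariance this homomorphism is zero.
By Lemmas \ref{lem:ball} and \ref{lem:homotopy}(i), its image contains the class of the pull-back of $\alpha$ to $Q(C,N)$.
So this pull-back is a boundary, and Proposition \ref{prop:cancel} shows that $\alpha$ is a boundary.
\end{proof}

\section{The localization theorem}
\label{sec:localization}

\begin{thm}\label{thm:main}
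Let $X$ be a noetherian, universally catenary scheme with a dimension function,
and let $Z\subset X$ be a closed subscheme with complement $U$.
Then $z_r(X,\bullet)/z_r(Z,\bullet)\to z_r(U,\bullet)$ is a quasi-isomorphism for every $r\in\Z$.
\end{thm}
\begin{proof}
The map is injective, and its image in degree $n$ is spanned by the generators of $z_r(U,n)$ that are extendable.
For an admissible pair on $\Delta^n$ we have $\delta(W)\leq r+n$.
So $\CH_{r+n}(W\setminus W')$ is free on the components of $W$ with $\delta=r+n$ that are not contained in $W'$.
The Gysin maps of cofaces and codegeneracies are the simplicial operators of $z_r$.
Hence the cokernel of our map is the complex $Q(\bullet)$ for the theory of Lemma \ref{lem:examples}(a).
It is acyclic by Theorem \ref{thm:acyclic}.
\end{proof}

\begin{cor}\label{cor:descent}
If moreover $X$ has finite dimension, then the natural maps
\[
\CH_r(X,n)\to\mathbb{H}^{-n}_{\mathrm{Zar}}(X,z_r(-,\bullet))\to\mathbb{H}^{-n}_{\mathrm{Nis}}(X,z_r(-,\bullet))
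\]
are isomorphisms.
In particular, if $X$ is smooth over a Dedekind ring, then $\CH^q(X,n)$ is the motivic cohomology group $H^{2q-n}(X,\Z(q))$ of \cite{Geisser04}.
\end{cor}
\begin{proof}
Let $Y'\to Y$ be a morphism of \'etale $X$-schemes of finite type which is an isomorphism over a reduced closed subscheme $S\subset Y$.
By Theorem \ref{thm:main}, the restrictions of $z_r$ from $Y$ and from $Y'$ to the complement of $S$ both have homotopy fiber $z_r(S,\bullet)$.
So $z_r(-,\bullet)$ sends elementary Nisnevich squares, and in particular Zariski squares, to homotopy cartesian squares.
The result follows from the theorem of Brown--Gersten and its Nisnevich analogue \cite[\S3.1]{MV99}.
\end{proof}

We turn to the homotopy coniveau towers.
For $Y$ of finite type over $X$, let $G_{(r)}(Y,n)$ be the $K$-theory spectrum of bounded coherent complexes on $Y\Delta^n$ with good support.
It is connective, and by d\'evissage it is the colimit of the spectra $G(W)$ over the good subsets $W$.
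Derived pull-back makes $G_{(r)}(Y,\bullet)$ a simplicial spectrum, whose realization we denote by $G_{(r)}(Y)$.

For $E\in\SH(X)$ and $Y\subset X$ open, let $E^W(Y\Delta^n)$ be the spectrum of $E$-cohomology with supports in $W$.
Let $E_{(r)}(Y)$ be the realization of the simplicial spectrum $n\mapsto\colim_WE^W(Y\Delta^n)$, with $W$ good.
We define $E_{(r),Z}(X)$ in the same way, using only the good subsets contained in $Z\Delta^n$.

\begin{thm}\label{thm:coniveau}
For every $r\in\Z$ and every $E\in\SH(X)$ there are fiber sequences
\[
G_{(r)}(Z)\to G_{(r)}(X)\to G_{(r)}(U),\qquad E_{(r),Z}(X)\to E_{(r)}(X)\to E_{(r)}(U).
\]
\end{thm}
\begin{proof}
For a good subset $W\subset X\Delta^n$, Quillen's localization theorem \cite{Quillen73} gives a fiber sequence
\[
G(W\cap Z\Delta^n)\to G(W)\to G(W\cap U\Delta^n).
\]
Passing to the colimit identifies the cofiber of $G_{(r)}(Z,n)\to G_{(r)}(X,n)$ with the colimit of the $G(W')$ over the extendable subsets $W'$.
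The cofiber of the map from this colimit to $G_{(r)}(U,n)$ is the colimit of the $G(W\setminus W')$ over the admissible pairs.
As $n$ varies, its $q$th homotopy groups form the complex $Q(\bullet)$ for the theory of Lemma \ref{lem:examples}(b).
These complexes are acyclic for all $q$.
The spectral sequence of the skeletal filtration converges, since that filtration is exhaustive and starts in degree zero.
Hence the realization of this last cofiber vanishes.

The argument for $E$ is the same, with Zariski excision in place of Quillen's theorem and with Lemma \ref{lem:examples}(c).
\end{proof}

\section{Higher Chow groups and $G$-theory}
\label{sec:ss}

We now let $r$ vary, and write $G_{(r/r-1)}$ for the cofiber of $G_{(r-1)}\to G_{(r)}$.
Alternating sums of lengths at the points with $\delta=r+n$ define a homomorphism
\[
\cl\colon\pi_0G_{(r)}(Y,n)\to z_r(Y,n)
\]
which vanishes on the image of $\pi_0G_{(r-1)}(Y,n)$.
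It commutes with flat pull-backs and with push-forwards along closed immersions.
It also commutes with restriction to a face $F$ of codimension one.
To see this, note that $G_0(W)$ is generated by the classes $[\OO_V]$ of the integral closed subschemes $V\subset W$.
If $V\subset YF$, then $\delta(V)<r+n$, and $[\OO_V]$ restricts to zero because $F$ is a principal divisor.
Otherwise $[\OO_V]$ restricts to $[\OO_{V\cap YF}]$, whose cycle is the intersection product when $\delta(V)=r+n$ and is zero when $\delta(V)<r+n$.

A map from a diagram of connective spectra to a diagram of abelian groups is determined by its effect on $\pi_0$.
We therefore obtain a natural map of spectra
\begin{equation}\label{eq:cycle}
\cl\colon G_{(r/r-1)}(Y)\to z_r(Y,\bullet).
\end{equation}
If $Y$ is the spectrum of a field, then (\ref{eq:cycle}) is an equivalence by \cite[\S6]{FS02}; see \cite[\S6]{Levine08} for a second proof.

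\begin{prop}\label{prop:layers}
The map $\cl\colon G_{(r/r-1)}(X)\to z_r(X,\bullet)$ is an equivalence.
\end{prop}
\begin{proof}
Let $\mathcal C(Y)$ be the cofiber of (\ref{eq:cycle}). It depends only on $Y_{\mathrm{red}}$.
By noetherian induction we may assume that $X$ is reduced and that $\mathcal C(Z)=0$ for all proper closed subsets $Z$.
Theorems \ref{thm:main} and \ref{thm:coniveau} then give $\mathcal C(X)\simeq\mathcal C(U)$ for every nonempty open subset $U$.

Let $\eta$ be a generic point of $X$, and let $W\subset\Delta^n_{k(\eta)}$ be good.
The closure of $W$ becomes good over a small enough neighborhood of $\eta$.
Indeed, it suffices to remove the closures of the images of those components of the sets $\overline W\cap XF$ that do not meet the fiber over $\eta$.
Since $G$-theory and cycles commute with filtered colimits of localizations, we get
\[
\mathcal C(X)\simeq\colim_{U\ni\eta}\mathcal C(U)\simeq\mathcal C(\Spec(k(\eta)))=0.\qedhere
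\]
\end{proof}

\begin{thm}\label{thm:ss}
Let $X$ be a noetherian, universally catenary scheme of finite dimension with a dimension function.
There is a strongly convergent spectral sequence
\[
E^1_{p,q}=\CH_p(X,p+q)\Longrightarrow G_{p+q}(X).
\]
If $X$ is regular, it takes the form $E_2^{p,q}=\CH^{-q}(X,-p-q)\Rightarrow K_{-p-q}(X)$ after reindexing.
\end{thm}
\begin{proof}
For $r\geq\delta(X)$ all closed subsets are good, so $G_{(r)}(X)\simeq G(X)$ by the homotopy invariance of $G$-theory \cite{Quillen73}.
Since $X$ has finite dimension, $\delta$ has a minimum $\delta_0$ on $X$.
The spectrum $G_{(r)}(X,n)$ vanishes for $r+n<\delta_0$, so $G_{(r)}(X)$ is $(\delta_0-r)$-connective.
Thus the spectral sequence of the tower $G_{(r)}(X)$ converges strongly, with a finite filtration in each degree.
Proposition \ref{prop:layers} identifies its first page.
For regular $X$ we have $G(X)\simeq K(X)$.
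\end{proof}

\begin{cor}\label{cor:rational}
Let $X$ be a regular noetherian scheme of finite dimension.
The spectral sequence of Theorem \ref{thm:ss} degenerates after tensoring with $\Q$,
and it identifies $\CH^q(X,n)_\Q$ with the Adams eigenspace $K_n(X)_\Q^{(q)}$.
\end{cor}
\begin{proof}
On smooth $X$-schemes, $K$-theory is represented by $\mathbf{KGL}\in\SH(X)$,
and the second Adams operation is induced by an endomorphism $\psi$ of $\mathbf{KGL}_\Q$,
see \cite[\S5]{Riou10} and \cite[\S\S13--14]{CD19}.
Since $X\Delta^n$ is regular, the tower $G_{(r)}(X)$ coincides with the tower $\mathbf{KGL}_{(r)}(X)$.
So $\psi$ acts on its rationalization.

Let $y\in X\Delta^n$ be a point of codimension $q$.
The group $K_0$ of $\OO_{X\Delta^n,y}$ with support in $y$ is generated by the Koszul complex of a regular system of parameters.
This class is pulled back from the $q$th power of the Bott class, so $\psi$ multiplies it by $2^q$, as in \cite[\S5]{GS87}.
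Hence $\cl\circ\psi=2^q\cl$ on $\pi_0G_{(-q)}(X,n)_\Q$, and therefore also as maps of simplicial spectra.
By Proposition \ref{prop:layers}, $\psi$ acts by $2^q$ on the terms $\CH^q(X,n)_\Q$.
The differentials change $q$, so they vanish.
The finite filtration on $K_n(X)_\Q$ is then split by the eigenspaces of $\psi$.
\end{proof}

\begin{rem}
Motivic filtrations on the $K$-theory and the homotopy $K$-theory of arbitrary quasi-compact quasi-separated schemes
have been constructed in \cite{Bouis24} and \cite{BEM25}, with graded pieces that are not defined by cycles.
We do not compare them integrally with the filtration of Theorem \ref{thm:ss}.
Nor do we construct products or arbitrary pull-backs on the higher Chow groups of general regular schemes.
\end{rem}

\end{document}
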